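# Derived equivalent fivefolds have the same Hodge numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Chern number $c_1c_{n-1}$ of a smooth complex projective $n$-fold is a derived invariant, for every $n$. The proof computes it from the cyclic homology of a $\mathbb G_m$-torsor in characteristic $p$. We deduce that derived equivalent varieties of dimension at most five have the same Hodge numbers, and in fact isomorphic rational Hodge structures and André motives.

## 1. Introduction

Let $X$ be a smooth variety of dimension $n$ over a field in which $n!$ is invertible. The decomposition of the Hochschild complex [Ye] gives
$$HH_j(X)\cong\bigoplus_{a-b=j}H^b(X,\Omega^a_X).\tag{1}$$
For projective $X$, the left side depends only on $D^b(X)$. A conjecture attributed to Kontsevich [Ko] predicts that over $\mathbb C$ each Hodge number $h^{a,b}(X)$ also depends only on $D^b(X)$. Orlov [Or] conjectures that the rational Chow motive does too.

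The best previous results for arbitrary smooth complex projective varieties are as follows.

* Popa and Schnell [PS] proved that the isogeny class of $\operatorname{Pic}^0$ is a derived invariant. This gives all Hodge numbers for $n\le3$.
* For $n=4$, Abuaf [Ab1] treated the numbers $h^{a,0}$. The fourfold case was completed in 2026 by the observation, reported by Antieau, that the signature is a derived invariant; see the account in [Ab2, §1].
* Abuaf refined the signature and settled fivefolds with trivial canonical bundle, using the Libgober–Wood identity [Ab2]. He then proved the invariance of $h^{2,0}$ in every dimension [Ab3].

For general fivefolds these results leave $h^{1,1}$ and $h^{2,2}$ undetermined. More is known for special classes, such as holomorphic symplectic varieties [Ta, Ab3]. In positive characteristic, Hodge numbers are not derived invariants [AB].

**Theorem A.** *Let $X$ and $Y$ be derived equivalent smooth complex projective varieties of dimension at most five. For every $i$ there is an isomorphism of Hodge structures*
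$$H^i(X,\mathbb Q)\cong H^i(Y,\mathbb Q).$$
*In particular, $X$ and $Y$ have the same Hodge numbers and Picard number. Moreover, they have isomorphic motives in the sense of André. If both satisfy the Lefschetz standard conjecture, they have isomorphic homological motives.*

The main new ingredient holds in every dimension. Call $P\in D^b(X\times Y)$ *invertible* if it has an inverse under convolution. Say that $P$ *matches* line bundles $L$ on $X$ and $M$ on $Y$ if
$$P\otimes \mathrm{pr}_X^*L\cong P\otimes \mathrm{pr}_Y^*M.$$
Every derived equivalence has an invertible kernel, preserves dimension, and matches $\omega_X$ with $\omega_Y$ [Hu, 5.14, 5.21, 5.22].

**Theorem B.** *Let $X$ and $Y$ be smooth complex projective varieties of any dimension $n$. If an invertible kernel matches $L$ with $M$, then*
$$\int_Xc_1(L)\,c_{n-1}(X)=\int_Yc_1(M)\,c_{n-1}(Y).\tag{2}$$
*In particular, both*
$$\int_Xc_1(X)\,c_{n-1}(X)\qquad\text{and}\qquad\sum_i(-1)^i(i-n)^2\,b_i(X)$$
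*are derived invariants.*

We do not settle Kontsevich's conjecture for $n\ge6$. In dimension six we reduce it to $H^3$.

**Corollary C.** *For derived equivalent smooth complex projective sixfolds, the rational Hodge structures on $H^4$ are isomorphic and the numbers $b_3-2b_2$ agree. All Hodge numbers agree if $h^{3,0}$ and $h^{2,1}$ do.*

**Idea of the proof.** By Riemann–Roch, the number in (2) measures how $\sum(-1)^{a+b}\,a\,h^b(\Omega^a\otimes L^m)$ varies with $m$. Hochschild homology sees $a-b$, so we need information about $a+b$. In characteristic $p$, the Deligne–Illusie theorem relates the twists by $L^{p^2}$ and $L^p$ through a Hodge–de Rham spectral sequence. Every differential raises $a+b$ by exactly one. The resulting change in $\sum(-1)^{a+b}(a+b)h^{a,b}$ therefore depends only on the ranks of the differentials, counted with signs. Cyclic homology determines these ranks.

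Comparing a line bundle with its $p$-th power in this way goes back to Raynaud's proof of Kodaira vanishing [DI]. Kaledin [Ka] brought the Deligne–Illusie method into cyclic homology.

## 2. Lifting an equivalence to torsors

In this section $k$ is any field and all functors are derived. For a line bundle $N$ on $X$, put
$$U_N=\operatorname{Spec}_X\bigoplus_{m\in\mathbb Z}N^m.$$
An element $t\in k^\times$ defines an automorphism of $U_N$, with $t^*$ acting on $N^m$ by $t^m$.

**Lemma 1.** *Let $X,Y$ be smooth and projective over $k$, and let $P$ be an invertible kernel matching $N$ with $N'$. Put $U=U_N$ and $V=U_{N'}$. There is a kernel $Q$ on $U\times V$ which induces an equivalence $\operatorname{Perf}(U)\simeq\operatorname{Perf}(V)$ and satisfies $(t\times t)^*Q\cong Q$ for all $t\in k^\times$.*

*Proof.* Let $\pi:U\to X$ and $\varpi:V\to Y$ be the projections. Put $q=\pi\times\varpi$ and $\mathcal L=N\boxtimes N'^{-1}$. Choose an isomorphism $\varphi:P\otimes\mathcal L\to P$, and let $s:q^*\mathcal L\to\mathcal O$ be the tautological trivialization. Define $Q$ by a triangle
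$$q^*(P\otimes\mathcal L)\xrightarrow{\ q^*\varphi-1\otimes s\ }q^*P\xrightarrow{\ \alpha\ }Q\longrightarrow .$$
The first arrow is invariant under $t\times t$, so $(t\times t)^*Q\cong Q$.

Put $P_{i,j}=P\otimes(N^i\boxtimes N'^j)$, so that $q_*q^*P=\bigoplus P_{i,j}$. After applying $q_*$, the first arrow sends a summand $P_{i+1,j-1}$ to $P_{i,j}$ by $\varphi$, and to $P_{i+1,j-1}$ by $-1$. For each value of $i+j$, this is the telescope of a doubly infinite sequence of isomorphisms. On cohomology sheaves it is injective, and each term of the sequence maps isomorphically to the cokernel. Thus $\alpha$ induces isomorphisms
$$\bigoplus_jP_{0,j}\xrightarrow{\sim}q_*Q,\qquad \bigoplus_iP_{i,0}\xrightarrow{\sim}q_*Q.$$
Since $\pi$ and $\varpi$ are affine, the two maps adjoint to $\alpha$,
$$(1\times\varpi)^*P\to(\pi\times1)_*Q,\qquad(\pi\times1)^*P\to(1\times\varpi)_*Q,$$
are isomorphisms.

Let $\Phi$ and $\Psi$ be the functors with kernels $P$ and $Q$ on unbounded quasi-coherent derived categories. Then $\Phi$ is an equivalence, and we have obtained isomorphisms
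$$\alpha_1:\varpi^*\Phi\xrightarrow{\sim}\Psi\pi^*,\qquad \alpha_2:\Phi\pi_*\xrightarrow{\sim}\varpi_*\Psi .$$
They induce the same transformation $\Phi\to\varpi_*\Psi\pi^*$, namely the one given by $P\to q_*Q$. Hence, if $g:\pi^*E\to E'$ has adjoint $g^\flat:E\to\pi_*E'$, then $\Psi(g)\circ\alpha_1$ has adjoint $\alpha_2\circ\Phi(g^\flat)$. It follows that $\Psi$ is bijective on $\operatorname{Hom}(\pi^*E,E')$ for all $E$ and $E'$.

The objects $\pi^*E$ generate $D_{qc}(U)$, and $\Psi$ preserves direct sums. So $\Psi$ is fully faithful. Its image contains the generators $\varpi^*\Phi E$ of $D_{qc}(V)$, so it is an equivalence. Now restrict to compact objects. ∎

## 3. The Chern number

### 3.1. Two invariants of a mixed complex

A mixed complex is a graded vector space $C$ with anticommuting differentials $\delta$ and $B$ of degrees $-1$ and $+1$. Suppose that $H_*(C,\delta)$ is finite-dimensional, and let $u$ have degree $-2$.

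The $u$-adic filtration of $(C[u^{\pm1}],\delta+uB)$ gives a spectral sequence with pages $E_r(C)[u^{\pm1}]$, where $E_1(C)=H_*(C,\delta)$. Its differentials are $u^rd_r$, with $d_r$ of degree $2r-1$. Define Laurent polynomials
$$H_C(x)=\sum_j\dim E_1(C)_j\,x^j,\qquad R_C(x)=\sum_{r\ge1}\sum_j\operatorname{rank}\big(d_r|_{E_r(C)_j}\big)\,x^j.$$
Both are invariant under quasi-isomorphism, additive on direct sums, and multiplied by $x$ under a shift.

A bounded double complex $K^{a,b}$ gives a mixed complex with $C_j=\bigoplus_{a-b=j}K^{a,b}$, where $B$ raises $a$ and $\delta$ raises $b$. Then $C[u^{\pm1}]$ is the direct sum, over $c\in\mathbb Z$, of the subcomplexes $\bigoplus_{a,b}K^{a,b}u^{a+c}$. Up to shifts, each is $\operatorname{Tot}K$ filtered by $a$. Hence
$$E_r(C)_j=\bigoplus_{a-b=j}E_r^{a,b}(K),$$
compatibly with the differentials. Counting dimensions gives
$$\sum_{a,b}\dim E_1^{a,b}\,x^{a+b}-\sum_i\dim H^i(\operatorname{Tot}K)\,x^i=(1+x)\sum_{r,a,b}\operatorname{rank}(d_r^{a,b})\,x^{a+b}.$$
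Apply $x\,d/dx$ at $x=-1$. Since $a+b\equiv a-b\pmod 2$, we get
$$\sum_{a,b}(-1)^{a+b}(a+b)\dim E_1^{a,b}-\sum_i(-1)^i\,i\,\dim H^i(\operatorname{Tot}K)=-R_C(-1).\tag{3}$$

### 3.2. Characteristic $p$

**Proposition 2.** *Let $k$ be a perfect field of characteristic $p>n+1$. Let $X,Y$ be smooth projective $n$-folds over $k$ which lift to $W_2(k)$. If an invertible kernel matches $L$ with $M$, then (2) holds as an equality of integers.*

*Proof.* Enlarging $k$, we may fix $t\in k^\times$ of infinite order.

Put $N=L^p$. A local generator of $L$ has a $p$-th tensor power $z$, which generates $N$. Two such generators differ by the $p$-th power of a unit. So each $N^m$ has a flat connection $\nabla$ for which the sections $z^m$ are horizontal.

Fix a finite affine cover of $X$. Let $C_m(X)$ be the mixed complex of the alternating Čech double complex of $(\Omega_X^\bullet\otimes N^m,\nabla)$. Define $C_m(Y)$ in the same way from $N'=M^p$.

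**Step 1. The polynomials $H_{C_1}$, $H_{C_p}$ and $R_{C_p}$ agree for $X$ and $Y$.**

Let $U=U_N$ and $V=U_{N'}$. We use three standard facts.

* The mixed complex of a dg category defines a functor from the homotopy category of dg categories to the derived category of mixed complexes [Ke2, §5]. Isomorphic kernels give the same morphism in that homotopy category [To, §8].
* For a quasi-compact separated $k$-scheme, the mixed complex of its category of perfect complexes is naturally isomorphic to the derived global sections of its sheafified Hochschild mixed complex [Ke1, §5.2].
* For a smooth algebra of dimension $d<p$, consider the maps
$$f_0\otimes\dots\otimes f_a\longmapsto\frac1{a!}f_0\,df_1\wedge\dots\wedge df_a\qquad(a\le d),$$
extended by zero for $a>d$. They give a quasi-isomorphism from the Hochschild complex to $\bigoplus\Omega^a[a]$ which carries Connes' operator to the de Rham differential [Lo, 1.3.16, §2.3, 3.4.4]; compare [Ye, Theorem 4.8].

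Since $\dim U=n+1<p$, the mixed complex of $\operatorname{Perf}(U)$ is therefore the Čech–de Rham mixed complex $C(U)$ for the cover pulled back from $X$. This identification respects $t^*$. By Lemma 1 there is an isomorphism $C(U)\cong C(V)$, in the derived category of mixed complexes, which commutes with $t^*$.

Decompose by weights: $C(U)=\bigoplus_mC(U)_m$, with $t^*$ acting on $C(U)_m$ by $t^m$. These scalars are distinct, so the components of our isomorphism between different weights vanish. Its diagonal components are then isomorphisms on homology. Thus $C(U)_m\cong C(V)_m$ for every $m$.

Regard $z$ as a fibre coordinate on $U$. The form $\eta=dz/z$ is globally defined, because the transition functions are $p$-th powers. It gives a splitting
$$\Omega_U^a=\pi^*\Omega_X^a\oplus\eta\wedge\pi^*\Omega_X^{a-1}.$$
For a local form $\gamma$ on $X$ we have
$$d(z^m\gamma)=z^m(d\gamma+m\,\eta\wedge\gamma).$$
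Consequently $C(U)_m=C_m(X)\oplus\eta\wedge C_m(X)$ as a complex for $\delta$. If $p\mid m$, this is a decomposition of mixed complexes. Hence
$$H_{C(U)_m}=(1+x)H_{C_m(X)}\quad\text{for all }m,\qquad R_{C(U)_p}=(1+x)R_{C_p(X)}.$$
The same holds for $Y$. Cancelling $1+x$ completes Step 1.

**Step 2. These polynomials determine the Chern number.**

Put $h_m^{a,b}=\dim H^b(X,\Omega_X^a\otimes N^m)$ and
$$S_\pm(m)=\sum_{a,b}(-1)^{a+b}(a\pm b)\,h_m^{a,b}.$$
The number $S_-(m)=-H'_{C_m(X)}(-1)$ is determined by $H_{C_m(X)}$.

Let $\mathrm{Fr}:X\to X^{(1)}$ be the relative Frobenius. Since $X$ lifts to $W_2(k)$ and $n<p$, the theorem of Deligne and Illusie [DI, Théorème 2.1] gives
$$\mathrm{Fr}_*\Omega_X^\bullet\cong\bigoplus_a\Omega^a_{X^{(1)}}[-a]$$
in the derived category of $\mathcal O_{X^{(1)}}$-modules. Tensor with the Frobenius twist $N^{(1)}$. The left side becomes $\mathrm{Fr}_*(\Omega_X^\bullet\otimes N^p,\nabla)$, so
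$$\dim\mathbb H^i(X,\Omega_X^\bullet\otimes N^p)=\sum_{a+b=i}h_1^{a,b}.$$
Formula (3) for $C_p(X)$ now reads
$$S_+(p)-S_+(1)=-R_{C_p(X)}(-1).\tag{4}$$

Let $x_1,\dots,x_n$ be the Chern roots of $T_X$. Differentiating $\prod_i(1-ye^{-x_i})$ at $y=1$ gives
$$\sum_a(-1)^aa\operatorname{ch}(\Omega_X^a)\operatorname{td}(X)=-\sum_i\frac{x_i}{e^{x_i}-1}\prod_{j\ne i}x_j=-c_{n-1}(X)+\frac n2c_n(X).$$
By Hirzebruch–Riemann–Roch,
$$S_+(m)+S_-(m)=2\sum_a(-1)^aa\,\chi(\Omega_X^a\otimes L^{pm})=n\int_Xc_n-2pm\int_Xc_1(L)c_{n-1}.$$
Subtract the cases $m=p$ and $m=1$, and use (4):
$$2p(p-1)\int_Xc_1(L)\,c_{n-1}(X)=R_{C_p(X)}(-1)+S_-(1)-S_-(p).\tag{5}$$
By Step 1, the right side is the same for $X$ and $Y$. ∎

For example, let $L$ have degree $d>0$ on an elliptic curve. Then $S_-(m)=-pmd$. The only nonzero differential is $\nabla:H^0(L^{p^2})\to H^0(\Omega^1\otimes L^{p^2})$, of rank $(p^2-p)d$. Both sides of (5) equal $2p(p-1)d$.

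### 3.3. Proof of Theorem B

Spread out $X,Y,L,M$, the kernel and its inverse over a finitely generated subring $A\subset\mathbb C$. Spread out also the matching isomorphism and the isomorphisms of the two convolutions with the structure sheaves of the diagonals. After localizing, $A$ is smooth over $\mathbb Z$, both families are smooth and projective, and the kernels are perfect.

Choose a closed point of $\operatorname{Spec}A$ with residue field $k$ of characteristic $p>n+1$. By smoothness, $A\to k$ lifts to $W_2(k)$. Proposition 2 therefore applies to the fibres at this point. Chern numbers are constant in the family, which proves (2). Taking $L=\omega_X$ and $M=\omega_Y$ gives the invariance of $c_1c_{n-1}$.

The Libgober–Wood identity [LW] states that
$$\sum_{a,b}(-1)^{a+b}\Big(a-\frac n2\Big)^2h^{a,b}=\frac n{12}\int c_n+\frac16\int c_1c_{n-1}.$$
We have $(a+b-n)^2+(a-b)^2=2(a-\frac n2)^2+2(b-\frac n2)^2$. Hodge symmetry and (1) then give
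$$\sum_i(-1)^i(i-n)^2b_i=\frac n3\int c_n+\frac23\int c_1c_{n-1}-\sum_j(-1)^jj^2\dim HH_j.$$
Since $\int c_n=\sum(-1)^j\dim HH_j$, every term on the right is a derived invariant. ∎

## 4. Relations between the motives

Let $X,Y$ be derived equivalent smooth complex projective $n$-folds, with $n\ge2$. The Mukai vector of the kernel induces an isomorphism
$$F:H^*(X,\mathbb Q)\to H^*(Y,\mathbb Q)$$
which preserves the parity of the degree [Hu, §5.2].

Consider André's category of motives modelled on disjoint unions of products of $X$, $Y$ and $\mathbb P^1$. It is a semisimple Tannakian category over $\mathbb Q$, with Betti cohomology as fibre functor [An, §4]. Let $G$ be the subgroup of its Tannakian group acting trivially on $\mathbb Q(1)$. We use the following standard properties.

* The reductive group $G$ acts faithfully on $H^*(X)\oplus H^*(Y)$. It preserves degrees, cup products and integration, and fixes algebraic classes on products. In particular $F$ is $G$-equivariant.
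* The group $G(\mathbb R)$ contains the circle acting on $H^{a,b}$ by $z^{a-b}$, and hence the Weil operator $J$. By the Lefschetz $(1,1)$ theorem, $(H^2)^G=\mathrm{NS}_{\mathbb Q}$.
* The Tannakian group is generated by $G$ and the weight cocharacter. So a $G$-isomorphism $H^i(X)\to H^i(Y)$ is an isomorphism of motives, and hence of Hodge structures.

The representation ring $R(G)$ is a free abelian group and injects into $R(G_{\mathbb C})$. Put
$$\Delta_i=[H^i(X,\mathbb Q)]-[H^i(Y,\mathbb Q)]\in R(G).$$
Then $\Delta_0=0$, and hard Lefschetz gives $\Delta_{2n-i}=\Delta_i$. Write $\rho$ for the Picard number.

**Proposition 3.** *In every dimension $n\ge 2$:*

1. $\sum_{i\text{ even}}\Delta_i=\sum_{i\text{ odd}}\Delta_i=0$.
2. $\Delta_1=0$.
3. *If $c\equiv n\pmod2$, then $\sum_{i\equiv c\ (\mathrm{mod}\ 4)}\Delta_i=0$.*
4. $\Delta_2=(\rho(X)-\rho(Y))\,[\mathbb Q]$.

Parts 3 and 4 are equivariant refinements of Abuaf's results. The symmetrized pairing used in part 3 appears in [Ab2]. The evaluation map in part 4, and the use of commutation with complex conjugates, appear in [Ab3]. We give complete proofs.

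*Proof of 1 and 2.* Part 1 holds because $F$ is equivariant. By [PS] there is an isogeny $\operatorname{Alb}(X)\to\operatorname{Pic}^0(Y)$. Pulling back the Poincaré bundle gives a divisor class on $X\times Y$ which induces an isomorphism $H^{2n-1}(X)\to H^1(Y)$. Hard Lefschetz gives part 2. ∎

*Proof of 3.* Let $W_X=\bigoplus_{i\equiv n\ (2)}H^i(X,\mathbb Q)$, and let $\sigma$ act on its summand $H^i$ by $(-1)^{(i-n)/2}$. Up to a constant depending only on $n$, the Mukai pairing on $W_X$ is
$$\langle v,w\rangle=\int_X\sigma(v)\,w\,e^{c_1(X)/2}.$$
It is preserved by $F$ [Hu, 5.44]. Graded commutativity gives
$$\tfrac12\big(\langle v,w\rangle+(-1)^n\langle w,v\rangle\big)=\int_X\sigma(v)\,w\,\cosh(c_1(X)/2).$$
The class $\kappa_X=\sqrt{\cosh(c_1(X)/2)}$ is algebraic, invertible, and concentrated in degrees divisible by four. Hence $\kappa_YF\kappa_X^{-1}:W_X\to W_Y$ is a $G$-equivariant isometry for the forms $\int\sigma(v)w$. Its complexification is an isometry for the nondegenerate Hermitian forms
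$$\psi(v,w)=\int\sigma(Jv)\,\bar w.$$

These forms are invariant under
$$K=\{g\in G(\mathbb C):\bar g=JgJ^{-1}\}.$$
To identify $K$, choose ample classes on $X$ and $Y$. The Lefschetz decomposition and the Hodge–Riemann relations give a positive definite Hodge metric on $H^*(X)\oplus H^*(Y)$. For this metric, the adjoint of $g\in G(\mathbb C)$ is $J\bar g^{-1}J^{-1}$. So $G(\mathbb C)$ is stable under adjoints, and $K$ is its unitary subgroup. By polar decomposition, $K$ is a maximal compact subgroup, and $R(K)=R(G_{\mathbb C})$.

The equivariant signatures $[W^+]-[W^-]\in R(K)$ of $\psi$ thus agree for $X$ and $Y$. We compute them. For $i<n$, the summand $H^i\oplus H^{2n-i}$ has an invariant isotropic subspace of half its dimension, so it contributes zero.

The middle cohomology is the orthogonal sum of the spaces $\ell^rH^{n-2r}_{\rm prim}$, where $\ell$ is the ample class. By the Hodge–Riemann relations, $\psi$ is definite on the $r$-th summand, with sign $(-1)^{n(n-1)/2+r}$. Up to the common sign $(-1)^{n(n-1)/2}$, the signature is therefore
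$$\sum_{r\ge0}(-1)^r\big([H^{n-2r}]-[H^{n-2r-2}]\big)=\sum_{i\equiv n\ (2)}(-1)^{(i-n)/2}[H^i].$$
Together with part 1, this proves part 3. ∎

*Proof of 4.* Fix an ample line bundle on $Y$, with class $\ell$. Let $e$ be multiplication by $\ell$ on $H^{\rm ev}(Y,\mathbb C)$.

For $d=0,1,2$, let $\mathcal A_d$ be the space of operators on $H^{\rm ev}(Y,\mathbb C)$ given by contraction with $H^{2-d}(Y,\bigwedge^dT_Y)$. They have bidegree $(-d,2-d)$. Put $\mathcal A=\mathcal A_0\oplus\mathcal A_1\oplus\mathcal A_2$.

The Todd-corrected HKR isomorphisms identify the action of $HH^*$ on $HH_*$ with contraction [CRV, Theorem 1.4]. They identify the action of an equivalence on $HH_*$ with its cohomological transform [MS, Theorem 1.2]. Hence conjugation by any such transform preserves the spaces $\mathcal A$.

In particular,
$$\mathcal U=\{F\circ(\beta\cup-)\circ F^{-1}:\beta\in H^{0,2}(X)\}$$
is a subspace of $\mathcal A$, isomorphic to $H^{0,2}(X)$. Since $F$ is real, $[\mathcal U,\overline{\mathcal U}]=0$. Applying the same theorems to tensor product with powers of the ample bundle gives $[e,\mathcal A_d]\subset\mathcal A_{d-1}$, where $\mathcal A_{-1}=0$.

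For $\xi\in\mathcal A_d$, the operator $(-\operatorname{ad}e)^d\xi/d!$ is thus multiplication by a class $\lambda(\xi)\in H^{0,2}(Y)$. Since $\mathcal A_1$ and $\mathcal A_2$ kill $1$, we have
$$\xi(\exp(z\ell))=z^d\lambda(\xi)\exp(z\ell).\tag{6}$$
The transpose of $\xi$ for the Poincaré pairing is
$$\xi^{T}=(-1)^d\xi.\tag{7}$$
This is clear for $d=0$. For $d=1$ it holds because $\xi$ is a derivation of degree zero which kills $H^{2n}$. For $d=2$, note that $(\operatorname{ad}e)^2$ commutes with transposition and, by $\mathfrak{sl}_2$-theory, is injective on endomorphisms of degree $-2$. So this case follows from the case $d=0$.

Let $\mathcal U_d\subset\mathcal A_d$ be the projection of $\mathcal U\cap(\mathcal A_0\oplus\dots\oplus\mathcal A_d)$. Taking terms of lowest degree in $[\mathcal U,\overline{\mathcal U}]=0$ gives $[\mathcal U_d,\overline{\mathcal U_{d'}}]=0$ for all $d,d'$. We claim that
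$$\lambda:\mathcal U_0\oplus\mathcal U_1\oplus\mathcal U_2\longrightarrow H^{0,2}(Y)\quad\text{is injective.}\tag{8}$$

First consider each summand. Injectivity on $\mathcal U_0$ is clear, and on $\mathcal U_2$ it follows from the injectivity of $(\operatorname{ad}e)^2$. If $\xi\in\mathcal U_1$ and $\lambda(\xi)=0$, then $\xi$ commutes with $e$ and preserves primitive cohomology. By (7) and $J\xi=-\xi J$, its adjoint there for the Hodge metric is $\bar\xi$. So $\xi$ is normal. It is also nilpotent, having bidegree $(-1,1)$. Thus it vanishes on primitive cohomology, and $\xi=0$.

Next let $\xi\in\mathcal U_d$ and $\zeta\in\mathcal U_{d'}$, with $d\ne d'$. For real $z,w$, apply $\xi\bar\zeta=\bar\zeta\xi$ to $\exp(z\ell)$ and pair with $\exp(w\ell)$. Equations (6) and (7) give
$$\big((-w)^dz^{d'}-(-w)^{d'}z^d\big)(z+w)^{n-2}\int_Y\lambda(\xi)\,\overline{\lambda(\zeta)}\,\ell^{n-2}=0.$$
The integral must vanish. So the spaces $\lambda(\mathcal U_d)$ are mutually orthogonal for the definite Hodge–Riemann form on $H^{0,2}(Y)$. This proves (8).

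For an integer $z$, define a $G$-equivariant map $\theta_z:H^2(X,\mathbb Q)\to H^2(Y,\mathbb Q)$ by
$$\theta_z(\beta)=\Big[\exp(-z\ell)\cdot F\big(\beta\cup F^{-1}(\exp(z\ell))\big)\Big]_2,$$
where the bracket denotes the component of degree two. Choose a basis of $H^{0,2}(X)\cong\mathcal U$ lifting bases of the three spaces $\mathcal U_d$. By (6) and (8), its images under $\theta_z$ are polynomials in $z$ with linearly independent leading coefficients. Hence $\theta_z$ is injective on $H^{0,2}(X)$ for large $z$.

The kernel of $\theta_z$ is then a rational Hodge substructure of type $(1,1)$, so it lies in $\mathrm{NS}(X)_{\mathbb Q}=H^2(X)^G$. Every nontrivial irreducible representation of $G$ therefore occurs in $H^2(Y)$ at least as often as in $H^2(X)$. By symmetry the multiplicities are equal. The trivial representation occurs with multiplicities $\rho(X)$ and $\rho(Y)$. ∎

## 5. Proofs of Theorem A and Corollary C

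*Proof of Theorem A.* Derived equivalent curves are isomorphic, so assume $n\ge2$. It suffices to show that $\Delta_i=0$ for all $i\le n$. We use the four parts of Proposition 3 and the fact that $R(G)$ is torsion-free.

For $n\le3$, parts 1 and 2 suffice. For $n=4$ they give $\Delta_1=\Delta_3=0$, and part 3 gives $2\Delta_2=0$ and $\Delta_4=0$.

Let $n=5$, and put $r=\rho(X)-\rho(Y)$. Parts 2 and 3 give
$$\Delta_1=0,\qquad2\Delta_3=0,\qquad2\Delta_1+\Delta_5=0,$$
so all odd $\Delta_i$ vanish. Parts 1 and 4 give
$$\Delta_2=r[\mathbb Q],\qquad\Delta_4=-r[\mathbb Q].$$
By Theorem B,
$$0=\sum_i(-1)^i(i-5)^2\dim\Delta_i=2(9r-r)=16r.$$
Hence $r=0$ and all $\Delta_i$ vanish. So $H^i(X)$ and $H^i(Y)$ are isomorphic as André motives, and as Hodge structures.

Finally, if $X$ and $Y$ satisfy the Lefschetz standard conjecture, so do all products of $X$, $Y$ and $\mathbb P^1$. All motivated correspondences in our category are then algebraic [An, §2]. This includes the isomorphisms just found and their inverses. ∎

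*Proof of Corollary C.* For $n=6$, with $r$ as above, Proposition 3 gives
$$\Delta_1=\Delta_4=0,\qquad\Delta_2=r[\mathbb Q],\qquad\Delta_6=-2r[\mathbb Q],\qquad\Delta_5=-\Delta_3.$$
Theorem B gives $16r-9\dim\Delta_3-\dim\Delta_5=0$, that is, $\dim\Delta_3=2r$. This is the invariance of $b_3-2b_2$.

If $h^{3,0}$ and $h^{2,1}$ agree, then $\Delta_3$ restricts to zero on the Hodge circle. Hence $r=0$, and every $\Delta_i$ restricts to zero on that circle. So all Hodge numbers agree. ∎
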